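\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\aq}[4]{\operatorname{D}_{#1}(#2|#3;#4)}
\newcommand{\aqdim}[2]{\operatorname{AQ-dim}_{#2}{#1}}
\newcommand{\LL}[2]{\operatorname{L}_{#1|#2}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\CC}{\operatorname{C}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\hgt}{\operatorname{height}}
\newcommand{\fd}{\operatorname{fd}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\bsf}{{\boldsymbol f}}
\newcommand{\bsg}{{\boldsymbol g}}
\newcommand{\bsx}{{\boldsymbol x}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\fQ}{{\mathfrak Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cJ}{{\mathcal J}}
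\newcommand{\cL}{{\mathcal L}}
\newcommand{\dd}{\partial}
\newcommand{\vf}{\varphi}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{first}{Theorem I}
\newtheorem*{second}{Theorem II}
\newtheorem*{third}{Theorem III}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{exa}{Examples}

\begin{document}

\title[Rigidity for algebra retracts]
{Rigidity of Andr\'e-Quillen homology of algebra retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\vf\colon R\to S$ and $\psi\colon S\to R$ be homomorphisms of
commutative noetherian rings with $\vf\circ\psi=\operatorname{id}_S$.
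We prove that if the Andr\'e-Quillen homology functor $\aq nSR-$ vanishes
for a single $n\ge3$, then $\psi$ is complete intersection at every prime
contracted from $S$, and hence $\aq iSR-=0$ for all $i\ge3$.  Avramov and
Iyengar obtained this when $\lfloor\frac{n-1}2\rfloor!$ is invertible in
$S$.  Here nothing is assumed about characteristics or flat dimensions.
When $\psi$ is essentially of finite type, it is enough that one of its
cotangent modules of order at least $2$ have finite projective dimension.
\end{abstract}

\maketitle

\section*{Introduction}

All rings in this paper are commutative and noetherian.

To a homomorphism $\vf\colon R\to S$, Andr\'e \cite{hca} and Quillen
\cite{Qu} attach a cotangent complex $\LL SR$, and with it homology
functors $\aq nSR-$ on $S$-modules.  We write $\aqdim SR$ for the supremum
of the degrees in which these functors are not zero.  Our subject is
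\emph{rigidity}: whether the vanishing of one functor forces that of all
higher ones.  The following results are known.
\begin{enumerate}[{\rm(A)}]
\item
If $\aq nSR-=0$ with $n=1$ or $n=2$, then $\aqdim SR<n$; see \cite{hca},
\cite{Qu}, \cite{lci}.
\item
If $\vf$ is locally of finite flat dimension and $\aq nSR-=0$ for some
$n\ge2$, then $\aqdim SR\le1$.  Avramov \cite{lci} proved this when
$\lfloor\frac n2\rfloor!$ is invertible in $S$, and Briggs and Iyengar
\cite{BI} proved it in general.
\item
If $\vf$ has a \emph{section}, that is, a ring homomorphism
$\psi\colon S\to R$ with $\vf\circ\psi=\operatorname{id}_S$, and
$\aq nSR-=0$ either for all $n\gg0$ or for one $n\ge3$ with
$\lfloor\frac{n-1}2\rfloor!$ invertible in $S$, then $\aqdim SR\le2$.
This is due to Avramov and Iyengar \cite[Theorem I]{AI}.
\item
If $S$ has positive characteristic and $\aq nSR-=0$ for all $n\gg0$, then
$\aqdim SR\le2$, as conjectured by Quillen.  This is a recent theorem of
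Sch\"urg \cite{Sc}, whose paper also describes the contributions of Turner
and of Liu.
\end{enumerate}

At a prime of residual characteristic $p>0$, the rigidity statement in (C)
covers only the degrees $n\le2p$.  The other results do not remove this
restriction: (D) needs vanishing in all large degrees, while (B) can be
applied to $\vf$ or to $\psi$ only if that map is known beforehand to have
finite flat dimension.  Our main result removes it for every retract.
The notion of complete intersection in its statement is that of
\cite{lci}; it is recalled in \ref{cohen}.

\begin{first}
For a homomorphism $\vf\colon R\to S$ with a section $\psi$ the conditions
below are equivalent.
\begin{enumerate}[{\quad\rm(i)}]
\item $\aqdim SR<\infty$.
\item $\aqdim SR\le2$.
\item $\aq nSR-=0$ for some $n\ge3$.
\item For each maximal ideal $\fn$ of $S$ there is an $n\ge3$ with
$\aq nSR{S/\fn}=0$.
\item $\psi$ is complete intersection at $\vf^{-1}(\fn)$ for each
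$\fn\in\Spec S$.
\end{enumerate}
\end{first}

The equivalence of (i), (ii), and (v) is contained in \cite{AI}; conditions
(iii) and (iv) are new.  Together with (A), the theorem shows that the
homology of a retract is rigid in every positive degree: if $\aq nSR-=0$
for some $n\ge1$, then $\aq iSR-=0$ for all $i\ge n$.

The proof needs less than the vanishing of a functor.  If $\psi$ is
essentially of finite type, then $\LL RS$ is represented by a non-negative
complex of finite projective $R$-modules.  The cokernel $\CC_n(\psi)$ of
its differential $\dd_{n+1}$ is the $n$th \emph{cotangent module} of
$\psi$; it is determined up to projective summands.  Briggs and Iyengar
\cite[Theorem B]{BI}, extending Briggs' theorem on conormal modules
\cite{Br}, showed that these modules detect the complete intersection
property among maps of finite flat dimension.  For sections that
restriction is not needed.

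\begin{second}
Let $\psi$ be a section of $\vf\colon R\to S$ that is essentially of finite
type.  For $\fn\in\Spec S$ and $\fm=\vf^{-1}(\fn)$ the conditions below are
equivalent.
\begin{enumerate}[{\quad\rm(i)}]
\item $\pd_{R_\fm}\CC_n(\psi)_\fm<\infty$ for some $n\ge2$.
\item $\psi$ is complete intersection at $\fm$.
\end{enumerate}
\end{second}

\begin{exa}
Let $R=\bigoplus_{i\ge0}R_i$ be a graded ring, with $S=R_0$ local with
residue field $k$.  If some $R_i$ has infinite projective dimension over
$S$, then $\aq nSRk\ne0$ for every $n\ge3$.  Indeed, the graded $R$-modules
$\Tor^S_j(k,R)$ are all non-zero, and remain so after localization at the
homogeneous maximal ideal.  Complete intersection homomorphisms have finite
flat dimension, so Theorem I applies.

The map $k[x]/(x^2)\to k$ is not complete intersection, but its cotangent
modules are free.  Thus, Theorem II fails for maps that are not sections.
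The retract $k\to k[x,y]/(x,y)^2\to k$ shows that $\CC_n(\psi)$ cannot be
replaced by $\CC_n(\vf)$.
\end{exa}

In \cite[(7.5)]{AI} result (C) is extended to pairs of maps whose
composition is complete intersection.  In that generality we remove the
factorial under a hypothesis on the target.  It holds, for instance, when
$S$ is Gorenstein or $\wh S$ is normal.

\begin{third}
Let $\psi\colon Q\to(R,\fm)$ and $\vf\colon R\to(S,\fn,l)$ be local
homomorphisms, such that $\vf\circ\psi$ is complete intersection at $\fn$
and $\wh S$ is Gorenstein at its primes of height at most $1$.  If
$\aq nSRl=0$ for some $n\ge3$, then $\psi$ is complete intersection at
$\fm$, and $\aq iSRl=0$ for all $i\ge3$.
\end{third}

We do not know whether the hypothesis on $\wh S$ is necessary, nor whether
$n=1$ can be allowed in Theorem II.

The proof of (C) compares Andr\'e-Quillen homology with the deviations of a
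homomorphism, and the factorial comes from that comparison.  The proof of
(B) in \cite{BI} rests on a theorem of Avramov and Halperin
\cite[Theorem C]{AH}, which assumes finite flat dimension.  We borrow from
\cite{Br} and \cite{BI} the idea that a factorization through a perfect
complex restricts the quadratic part of a minimal model, and we replace the
theorem of Avramov and Halperin by two arguments that use the retraction.

Section \ref{sec:dg} contains two lemmas on DG algebras.  In Section
\ref{sec:models} they are applied to a minimal model adapted to the
retraction, and show that its homology stays bounded when certain variables
of degrees $1$, $2$, and $3$ are factored out.  In Section \ref{sec:purity}
the variables of degree $3$ are used to reduce the problem to the primes of
$S$ of height at most $1$.  Those primes are handled in Section
\ref{sec:height}, by means of the variables of degree $1$ and of big
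Cohen-Macaulay modules.  The theorems above are deduced in Section
\ref{sec:aq}.

\section{Differential graded algebras}
\label{sec:dg}

Our reference for DG (= differential graded) algebras and modules is
\cite{res}.

\begin{chunk}
\label{conventions}
DG algebras are non-negatively graded and graded commutative, and their
elements of odd degree have square zero.  We write $P[Y]$ for a DG algebra
obtained from a ring $P$ by adjoining finite sets $Y_i$ of variables of
degree $i\ge1$.  The variables are exterior for odd $i$ and polynomial for
even $i$; no divided powers are used.  For a $P$-algebra $D$ we set
$D[Y]=D\otimes_PP[Y]$.

Let $P$ be local with residue field $k$.  The differential of $P[Y]$ is
\emph{decomposable} if $\dd(Y)\subseteq(Y)^2$ holds in $k[Y]$.  Each
surjection $P\to R$ of local rings has a \emph{minimal model}: an extension
to a quasiisomorphism $P[Y]\to R$ whose source has decomposable
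differential; see \cite[\S7.2]{res}.
\end{chunk}

\begin{chunk}
\label{perfect}
A complex is \emph{perfect} if it is quasiisomorphic to a bounded complex
of finite projective modules.  Let $C$ be a non-negative complex of finite
free modules over a local ring with residue field $k$.  It is homotopy
equivalent to a \emph{minimal} one, whose $i$th term is free of rank
$\operatorname{rank}_k\HH_i(k\otimes C)$.  Thus, if $\HH(k\otimes C)$ is
bounded, then so is $\HH(M\otimes C)$ for every module $M$.
\end{chunk}

\begin{definition}
Let $k$ be a field and let $k[Y]$ have decomposable differential.  We say
that a variable $y$ of odd degree is \emph{radical} if there are only
finitely many $z\in Y$ for which $y$ occurs in the quadratic part of
$\dd(z)$.
\end{definition}

The name refers to the radical of the homotopy Lie algebra, cf.\
\cite[\S2]{Br}; no Lie algebras are needed below.  A radical variable
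remains radical modulo a DG ideal generated by other variables.  The next
lemma is modeled on arguments of Avramov and Halperin \cite[\S4]{AH}.

\begin{lemma}
\label{quotient}
Let $k[Y]$ have decomposable differential and bounded homology, and let
$y\in Y$ be a cycle.  If $|y|$ is even, or if $|y|$ is odd and $y$ is
radical, then $k[Y]/(y)$ has bounded homology.
\end{lemma}

\begin{proof}
When $|y|$ is even, $k[Y]/(y)$ is the cokernel of the injective chain map
given by multiplication with $y$, and the assertion follows.

Let $|y|$ be odd.  Set $e=|y|+1$ and $Z=Y\smallsetminus\{y\}$, and choose
$q$ with $\HH_j(k[Y])=0$ for $j>q$.  As a graded vector space, $k[Y]$ is
$k[Z]\oplus yk[Z]$.  For $a\in k[Z]$ write
\[
\dd(a)=\ov\dd(a)+y\chi(a)\qquad\text{with}\qquad
\ov\dd(a),\chi(a)\in k[Z]\,.
\]
Here $\ov\dd$ is the differential of $k[Y]/(y)=k[Z]$, and $\chi$ is a
derivation of degree $-e$ that commutes with $\ov\dd$.  The exact sequence
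$0\to yk[Z]\to k[Y]\to k[Z]\to0$ yields exact sequences
\[
\HH_j(k[Y])\longrightarrow\HH_j(k[Z])
\xrightarrow{\ \HH(\chi)\ }\HH_{j-e}(k[Z])\,.
\]
Thus, $\HH(\chi)$ is injective on $\HH_j(k[Z])$ for $j>q$.

Decomposability gives $\chi(Z)\subseteq(Z)$.  The map induced by $\chi$ on
$(Z)/(Z)^2$ lowers degrees, and it kills almost all variables because $y$
is radical.  Hence its $N$th power is zero for some $N$.  The Leibniz rule
then gives $\chi^{iN}((Z)^i)\subseteq(Z)^{i+1}$ for $i\ge1$, so there is an
$s$ with $\chi^s(k[Z])\subseteq(Z)^{q+1}$.

Given $j>q+se$, let $t$ be the least integer with $j-te\le q$.  The map
$\HH(\chi)^t$ is injective on $\HH_j(k[Z])$.  It is also zero there, since
$t>s$ and $(Z)^{q+1}$ vanishes in degrees at most $q$.  Therefore,
$\HH_j(k[Z])=0$.
\end{proof}

Radical variables are produced by an adaptation of an argument of Briggs
\cite[\S2]{Br}.  A \emph{chain derivation} from $P[Y]$ to a DG module is a
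$P$-linear chain map $\delta$ of degree $0$ with
$\delta(ab)=\delta(a)b+a\delta(b)$.

\begin{lemma}
\label{derivation}
Let $P[Y]\to R$ be a minimal model of a surjection of local rings with
residue field $k$, and let $y\in Y_i$ with $i$ odd.  Assume that there are
a bounded complex $G$ of finite free $R$-modules, a chain derivation
$\delta\colon P[Y]\to G$, and an $R$-linear chain map
$\lambda\colon G\to\Sigma^ik$, such that $\lambda\delta(y)=1$ and
$\lambda\delta$ kills the other variables.  The variable $y$ is then
radical in $k[Y]$.
\end{lemma}

\begin{proof}
There is a semifree DG $P[Y]$-module $\wt G$ with finite basis and
$R\otimes_{P[Y]}\wt G=G$.  Indeed, if such a module has been found for the
subcomplex $G_{\le j}$, then its projection to $G_{\le j}$ is a surjective
quasiisomorphism, and so is surjective on cycles.  Lift the boundaries of
the basis elements of $G_{j+1}$ to cycles, and adjoin basis elements that
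kill these cycles.

Next we lift $\delta$ to a chain derivation $\theta\colon P[Y]\to\wt G$, by
induction on the degrees of the variables.  If $\theta$ is defined on
$P[Y_{<j}]$ and $z\in Y_j$, then $\theta(\dd z)$ is a cycle that maps to
$\dd\delta(z)$.  As $\wt G\to G$ is a surjective quasiisomorphism, some
preimage of $\delta(z)$ has boundary $\theta(\dd z)$; take it as
$\theta(z)$.

Set $\ov G=k\otimes_P\wt G$, and let $\theta$ also denote the induced map
$k[Y]\to\ov G$.  With $e$ ranging over the basis, define
\[
\wt\lambda\colon\ov G\to k[Y]\qquad\text{by}\qquad
\wt\lambda\Big(\sum e\,a_e\Big)=\sum\lambda(e)a_e\,.
\]
Modulo $(Y)$ this is the chain map induced by $\lambda$, so
$\wt\lambda(\dd e)\in(Y)$ for each $e$.  The composition
$\vartheta=\wt\lambda\theta$ is a derivation of $k[Y]$ of degree $-i$, with
$\vartheta(y)=1$ and $\vartheta(y')\in(Y)$ for all variables $y'\ne y$.

Let $z$ be a variable of degree greater than all the $|e|$.  We then have
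$\theta(z)=\sum e\,a_e$ with $a_e\in(Y)$, and hence
\[
\vartheta(\dd z)=\wt\lambda(\dd\theta(z))
=\sum\big(\wt\lambda(\dd e)\,a_e\pm\lambda(e)\,\dd(a_e)\big)\in(Y)^2\,.
\]
Write the quadratic part of $\dd(z)$ as $yv+w$, where $v$ is linear and
neither $v$ nor $w$ involves $y$.  Since $\vartheta(\dd z)\equiv v$ modulo
$(Y)^2$, we get $v=0$.
\end{proof}

\section{Models of factorizations}
\label{sec:models}

The notation introduced in this section stays in force through Section
\ref{sec:height}.

\begin{chunk}
\label{setup}
Let $Q$ be a complete local ring with residue field $k$, let $\bsg$ be a
$Q$-regular sequence, and let $I\subseteq(\bsg)$ be an ideal, minimally
generated by $\bsf=f_1,\dots,f_c$.  Set
\[
R=Q/I\qquad\text{and}\qquad S=Q/(\bsg)\,.
\]
We speak of the \emph{split case} when $Q=S[[\bsx]]$ and $\bsg=\bsx$.

Choose a complete regular local ring $P$ mapping onto $Q$.  Using prime
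avoidance, lift $\bsg$ to a $P$-regular sequence; then lift $\bsf$ to
elements of $(\bsg)P$.  We keep the same names for the lifts, and set
$A=P/(\bsg)$.  In the split case we take for $A$ a complete regular local
ring mapping onto $S$, and set $P=A[[\bsx]]$.

Primes of $S$ are identified with their inverse images in $P$, $A$, $Q$,
and $R$.
\end{chunk}

\begin{proposition}
\label{model}
Each minimal model $P[X]$ of $P\to Q$ extends to a minimal model $P[X,T]$
of $P\to R$, such that $\dd$ maps $T_1$ bijectively onto $\bsf$ and
\[
\dd(T_{i+1})\subseteq(\bsg,T_{\le i})\qquad\text{for all}\qquad i\ge0\,.
\]
\end{proposition}

\begin{proof}
Adjoin $T_1$ as prescribed, so that $\HH_0(P[X,T_1])=R$.  Assume that
$P[X,T_{\le i}]$ has been constructed for some $i\ge1$, with no homology in
degrees $1,\dots,i-1$.  Its quotient by the DG ideal $(\bsg,T_{\le i})$ is
$A[X]$.  Since $\bsg$ is regular on both $P$ and $Q$, we have
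\[
\HH_j(A[X])=\Tor^P_j(A,Q)=0\qquad\text{for}\qquad j\ge1\,.
\]
Thus, a minimal set of generators of $\HH_i(P[X,T_{\le i}])$ can be
represented by cycles in $(\bsg,T_{\le i})$.  Adjoin $T_{i+1}$ to kill
these cycles.

It remains to check decomposability.  For $t\in T_{i+1}$ with $i\ge1$ write
$\dd(t)=\sum_{u\in T_i}a_uu+w$, with $a_u\in P$ and $w\in P[X,T_{<i}]$.
The element $\sum a_u\dd(u)$ is a boundary in $P[X,T_{<i}]$.  This is a
relation between minimal generators of $I$ if $i=1$, and of
$\HH_{i-1}(P[X,T_{<i}])$ if $i\ge2$, so no $a_u$ is a unit.  The
coefficients in $\dd(t)$ of the variables from $X_i$ lie in $(\bsg)$.
\end{proof}

\begin{chunk}
\label{linear}
Fix a model as in the proposition.  The DG algebra
$Q[T]=Q\otimes_{P[X]}P[X,T]$ is a minimal model of $Q\to R$.  In $R[T]$ one
has $\dd(T_1)=0$, so $R[T]=R\oplus(T)$ as complexes, and
\[
\cL=(T)/(T)^2
\]
is a minimal complex of free $R$-modules with $\cL_i=RT_i$.  The
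composition $d\colon P[X,T]\to R[T]\to\cL$ is a chain derivation, with
$d(X)=0$ and $d(t)=t$ for $t\in T$.

Choose cycles in $\cL_3$ whose images form a basis of the image of
$\Ker(\dd^{\cL}_3)$ in $kT_3$.  Lift them to a subset $W$ of $PT_3$, and
extend $W$ to a basis $U\sqcup W$ of $PT_3$.  A linear change of the
variables $T_3$ does not affect Proposition \ref{model}, so from now on we
assume that $T_3=U\sqcup W$.  Thus, the elements of $W$ are cycles in
$\cL$, and the coefficient of any $u\in U$ in any cycle of $\cL$ is a
non-unit.
\end{chunk}

In positive characteristic $\cL$ need not be the cotangent complex of
$Q\to R$.  We only need to compare the two in low degrees, where the result
is essentially known; cf.\ \cite[\S2]{AHe}.

\begin{lemma}
\label{comparison}
There is a morphism $\gamma\colon\cL\to\LL RQ$ of complexes of $R$-modules,
such that $\HH_i(\gamma)$ is bijective for $i\le2$.
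\end{lemma}

\begin{proof}
Let $\cA\to R$ be a simplicial resolution by polynomial $Q$-algebras with
$\cA_0=Q$, and set $\cJ=\Ker(R\otimes_Q\cA\to R)$.  With $\operatorname{N}$
denoting normalization, one has $\LL RQ=\operatorname{N}(\cJ/\cJ^2)$ and
$\HH_i(\operatorname{N}\cJ)=\Tor_i^Q(R,R)$ for $i\ge1$.  By
\cite[\S6]{Qu} or \cite[(6.1), (15.8)]{hca}, the projection
$\cJ\to\cJ/\cJ^2$ induces isomorphisms
\[
\Tor^Q_1(R,R)\cong\HH_1(\LL RQ)\qquad\text{and}\qquad
\frac{\Tor^Q_2(R,R)}{\Tor^Q_1(R,R)^2}\cong\HH_2(\LL RQ)\,.
\]
The projection $(T)\to\cL$ induces isomorphisms of the same two modules
with $\HH_1(\cL)$ and $\HH_2(\cL)$.  Indeed, $(T)^2$ is zero in degrees
less than $2$, and in degree $2$ it is spanned by the products of cycles of
degree $1$.

The shuffle product turns $\operatorname{N}\cA$ into a DG algebra, and
$\operatorname{N}\cA\to R$ is a surjective quasiisomorphism.  Hence
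$Q[T]\to R$ lifts to a morphism of DG $Q$-algebras
$Q[T]\to\operatorname{N}\cA$, which is a comparison of projective
resolutions of $R$.  After tensoring with $R$ it maps $(T)$ to
$\operatorname{N}\cJ$ and $(T)^2$ to $\operatorname{N}(\cJ^2)$.  It
therefore induces a morphism $\gamma$ compatible with the isomorphisms
above.  Both complexes vanish in degrees less than $1$.
\end{proof}

\begin{chunk}
For a complex $L$, let $\tau_{\le n}L$ be the quotient complex
\[
0\to\Coker(\dd_{n+1})\to L_{n-1}\to L_{n-2}\to\cdots
\]
The hypothesis under which we work is the following:
\begin{equation}
\label{star}
\tau_{\le n}\LL RQ\ \text{ is perfect over $R$ for some $n\ge2$.}
\tag{$*$}
\end{equation}
\end{chunk}

\begin{theorem}
\label{bounded}
If \eqref{star} holds, then the DG algebras
\[
k[X,T]/(T_1)\qquad\text{and}\qquad k[X,T]/(T_1,T_2,U)
\]
have bounded homology.
\end{theorem}

\begin{proof}
By Lemma \ref{comparison}, in the derived category of $R$ the projection
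$\cL\to\tau_{\le2}\cL$ factors as
\[
\cL\longrightarrow\LL RQ\longrightarrow\tau_{\le n}\LL RQ
\longrightarrow\tau_{\le2}\LL RQ\cong\tau_{\le2}\cL\,.
\]
Thus, it factors through a bounded complex $G$ of finite free $R$-modules.

Fix $y\in T_1\sqcup U$ and set $i=|y|$.  Let $\xi\colon\cL\to\Sigma^ik$
send an element to the residue class of its coefficient of $y$.  It is a
chain map, as $\cL$ is minimal.  By \ref{linear} it kills the subcomplex
$\cL'=\Ker(\dd^{\cL}_3)\oplus\cL_{\ge4}$.  The natural map
$\cL/\cL'\to\tau_{\le2}\cL$ is a quasiisomorphism, so $\xi$ factors through
$G$ in the derived category.  Both $\cL$ and $G$ are bounded below
complexes of free modules, so there are chain maps
\[
\cL\xrightarrow{\ \sigma\ }G\xrightarrow{\ \lambda\ }\Sigma^ik
\]
with $\lambda\sigma$ homotopic to $\xi$.  Minimality of $\cL$ forces
$\lambda\sigma=\xi$.  Lemma \ref{derivation}, applied with
$\delta=\sigma d$, shows that $y$ is radical in $k[X,T]$.

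The homology of $k[X,T]$ is $\Tor^P(k,R)$, which is bounded because $P$ is
regular.  Now factor out, one at a time, the variables in $T_1$, then those
in $T_2$, and then those in $U$.  By Proposition \ref{model} each of them
is a cycle when its turn comes, so Lemma \ref{quotient} applies at every
step.
\end{proof}

\section{Purity}
\label{sec:purity}

We show that, under hypothesis \eqref{star}, the regularity of $\bsf$ is
decided in codimension one on $\Spec S$.

\begin{theorem}
\label{purity}
If \eqref{star} holds and $\bsf$ is $Q_\fp$-regular for every
$\fp\in\Spec S$ with $\dim S_\fp\le1$, then $\bsf$ is $Q$-regular.
\end{theorem}

\begin{proof}
Form the DG algebra
\[
B=P[X,T]/(\bsg,T_1)=A[X,T_{\ge2}]\,.
\]
By Proposition \ref{model} the ideal $B^+=(T_{\ge2})$ is a DG ideal, so
$B=A[X]\oplus B^+$ as complexes.  One has $B^+_j=0$ for $j\le1$, and
\[
B^+_2=AT_2\,,\qquad B^+_3=AT_3\oplus AX_1T_2\,.
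\]
In particular, $\dd(T_2)=0$ and $\dd(T_3)\subseteq AT_2$ hold in $B$.
Since $A/(\dd X_1)=S$, the module $\HH_2(B^+)$ is the cokernel of the
induced map $ST_3\to ST_2$.  That map is $S\otimes_R\dd_3^{\cL}$, so it
kills $W$.  Thus,
\begin{equation}
\label{coker}
\HH_2(B^+)=\Coker(\alpha\colon SU\to ST_2)\,,
\end{equation}
where $\alpha$ is a matrix with entries in the maximal ideal of $S$.

Let $\fp$ be a prime of $S$ with $\dim S_\fp\le1$, and let $l$ be its
residue field.  The complex $P[X,T_1]$ is quasiisomorphic to the Koszul
complex $Q[T_1]$ on $\bsf$.  By hypothesis, then,
$P[X,T_1]_\fp\to P[X,T]_\fp$ is a quasiisomorphism.  It is a map of
semifree DG modules over $P[X,T_1]_\fp$, so base change to $A[X]_\fp$
yields a quasiisomorphism $A[X]_\fp\to B_\fp$.  Hence $B^+_\fp$ is exact,
and \eqref{coker} gives
\begin{equation}
\label{onto}
\Coker(\alpha)_\fp=0\,.
\end{equation}
Being a bounded below exact complex of free $A_\fp$-modules, $B^+_\fp$ is
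contractible.  Thus, the projection $l\otimes_AB\to l[X]$ is a
quasiisomorphism.

We claim that $l\otimes_S\alpha$ is injective.  Set $C=B/(T_2,U)$.  This is
a complex of finite free $A$-modules, and $\HH(k\otimes_AC)$ is bounded by
Theorem \ref{bounded}.  By \ref{perfect}, so is $\HH(l\otimes_AC)$.  On the
other hand, $\Lambda=l[T_2,U]$ is a DG subalgebra of $l\otimes_AB$, over
which $l\otimes_AB$ is semifree, and $\Lambda$ acts on the quotient $l[X]$
through its augmentation $\Lambda\to l$.  This gives isomorphisms
\[
\HH(l\otimes_AC)\cong\Tor^\Lambda(l,l\otimes_AB)
\cong\Tor^\Lambda(l,l[X])\cong\Tor^\Lambda(l,l)\otimes_l\HH(l[X])\,.
\]
As $\HH_0(l[X])=l$, we conclude that $\Tor^\Lambda(l,l)$ is bounded.  If
$l\otimes_S\alpha$ had a non-zero element $u$ in its kernel, then the
exterior algebra $l[u]$ would be a tensor factor of the DG algebra
$\Lambda$, and $\Tor^{l[u]}(l,l)$ would be a direct summand of
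$\Tor^\Lambda(l,l)$.  This is impossible, because $|u|=3$ implies
$\Tor_{4j}^{l[u]}(l,l)\ne0$ for all $j\ge0$.

The claim and \eqref{onto} show that $l\otimes_S\alpha$ is bijective, so
$\alpha$ is a square matrix.  If $T_2$ were not empty, then $\det(\alpha)$
would be a non-unit.  By Krull's Principal Ideal Theorem it would lie in a
prime of $S$ of height at most $1$, contradicting \eqref{onto}.  Thus,
$T_2=\varnothing$.  This means that $\HH_1(Q[T_1])=0$, so $\bsf$ is
$Q$-regular.
\end{proof}

\section{Primes of small height}
\label{sec:height}

In this section we verify the hypothesis on $\bsf$ in Theorem \ref{purity}.

\begin{theorem}
\label{small height}
Assume that \eqref{star} holds, and let $\fp\in\Spec S$.  The sequence
$\bsf$ is $Q_\fp$-regular in each of the following cases.
\begin{enumerate}[{\quad\rm(a)}]
\item The ring $S_\fp$ is Gorenstein.
\item We are in the split case and $\dim S_\fp\le1$.
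\end{enumerate}
\end{theorem}

The proof uses big Cohen-Macaulay modules in the manner of the Order Ideal
Theorem of Evans and Griffith; see \cite{EG} and \cite[\S9.5]{BH}.  It is
given after two lemmas.

\begin{chunk}
\label{big}
Every complete local domain $(D,\fm_D)$ has a \emph{balanced big
Cohen-Macaulay module}: a module $M$ with $M\ne\fm_DM$, on which every
system of parameters of $D$ is a regular sequence.  Existence is due to
Hochster \cite{Ho} when $D$ contains a field, and to Y.~Andr\'e \cite{YA}
in general; for the passage from one system of parameters to all of them,
see \cite[(8.5.3)]{BH}.
\end{chunk}

\begin{chunk}
\label{notation}
Fix $\fp\in\Spec S$.  Let $P'$ be the completion of $P_\fp$, and set
$Q'=P'\otimes_PQ$ and $R'=P'\otimes_PR$.  Let $\fP$ be a prime of $P'$ in
the support of $R'$, and set
\[
h=\hgt\fP\qquad\text{and}\qquad r=\pd_{P'_\fP}Q'_\fP\,.
\]
The normalization $D$ of $P'/\fP$ is a complete local domain, finite over
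$P'/\fP$.  Let $K$ be its field of fractions, $l$ its residue field, and
$M$ a balanced big Cohen-Macaulay $D$-module.  Note that $\bsf$ maps to
zero in $D$, and $\bsg$ maps to zero in $l$.
\end{chunk}

The first lemma is well known.

\begin{lemma}
\label{flat}
One has $\fd_{P'}M\le h$.
\end{lemma}

\begin{proof}
The number $i=\fd_{P'}M$ is finite, as $P'$ is regular.  The functor
$\Tor^{P'}_i(M,-)$ is left exact and is non-zero on $P'/\fQ$ for some prime
$\fQ$, so it is non-zero on the residue field of $P'_\fQ$.  Thus, $\fQ$
contains $\fP$, and $M_\fQ$ has non-zero $i$th Koszul homology on a regular
system of parameters of $P'_\fQ$.  Now $\fQ$ contains
$\hgt(\fQ/\fP)=\hgt\fQ-h$ elements that form part of a system of parameters
of $P'/\fP$, and hence of $D$.  They form an $M$-regular sequence, so depth
sensitivity of Koszul homology \cite[(1.6.16)]{BH} yields $i\le h$.
\end{proof}

\begin{lemma}
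\label{cycle}
In both cases of Theorem {\rm\ref{small height}} the natural map
$\Tor^P_r(D,Q)\to\Tor^P_r(l,Q)$ is not zero.
\end{lemma}

\begin{proof}
(a) The ring $Q'$ is Gorenstein, because $\bsg$ is $Q'$-regular and
$Q'/(\bsg)$ is the completion of $S_\fp$.  In particular $Q'$ is a perfect
$P'$-module, so its minimal free resolution $F$ has length $r$.  That
resolution is self-dual.  Hence $F_r\cong P'$, and the entries of $\dd_r$
lie in $\Ker(P'\to Q')\subseteq\fP$.  A generator of $F_r$ therefore gives
a cycle in $D\otimes_{P'}F$, and its class in $\HH_r(l\otimes_{P'}F)$ is
not zero.

(b) Here $P$ is flat over $A$ and $Q=P\otimes_AS$.  Thus, the map in
question is $\HH_r(D\otimes_AF)\to\HH_r(l\otimes_AF)$, where $F$ is a
finite free resolution of $S$ over $A$.  The local homomorphism
$A_\fp\to P'\to D$ factors through $S_\fp$, and then through the completion
of $S_\fp$.  The image of this completion is a complete local domain of
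dimension at most $1$.  Its normalization $V$ is a field or a discrete
valuation ring, and $V$ is contained in $D$ because $D$ is normal.

The definition of $r$ gives $\HH_r(K\otimes_AF)=\Tor^P_r(K,Q)\ne0$, so the
$V$-module $\HH_r(V\otimes_AF)$ has positive rank.  As $V$ is a principal
ideal domain, $\Sigma^rV$ is a direct summand of the complex $V\otimes_AF$.
Hence $D\to l$ is a direct summand of the map in question.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{small height}}]
We keep the notation of \ref{notation}, and set
\[
\ov P=P/(\bsf)\qquad\text{and}\qquad E=\ov P[X,T]/(T_1)\,.
\]
Thus, $E$ is a complex of finite free $\ov P$-modules and $M$ is a
$\ov P$-module.  By Theorem \ref{bounded} and \ref{perfect}, the homology
of $M\otimes_{\ov P}E$ is bounded.

Since $M\ne\fm_DM$, the surjection $D\to l$ factors as $D\to M\to l$ with
$D$-linear maps.  Since $\bsg$ maps to zero in $l$, Proposition \ref{model}
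shows that $(T_{\ge2})$ is a DG ideal of $l\otimes_{\ov P}E$.  The natural
map $D[X]\to l[X]$ is therefore a composition of chain maps
\[
D[X]\longrightarrow D\otimes_{\ov P}E\longrightarrow M\otimes_{\ov P}E
\longrightarrow l\otimes_{\ov P}E\longrightarrow l[X]\,.
\]
By Lemma \ref{cycle} it is not zero on $\HH_r$.  Thus, the number
$s=\sup\{j\mid\HH_j(M\otimes_{\ov P}E)\ne0\}$ satisfies $r\le s<\infty$.

In $\ov P[X,T]$ the $c$ variables in $T_1$ are cycles.  The powers of
$(T_1)$ give a filtration by subcomplexes, split as a filtration of
$\ov P$-modules, whose $j$th subquotient is a sum of $\binom cj$ copies of
$\Sigma^jE$.  After tensoring with $M$ we get a subcomplex
$\Sigma^c(M\otimes_{\ov P}E)$ of $M\otimes_PP[X,T]$, such that the quotient
has no homology in degrees $s+c$ and higher.  Therefore,
\[
\Tor^{P'}_{s+c}(M,R')\cong\HH_{s+c}(M\otimes_PP[X,T])
\cong\HH_s(M\otimes_{\ov P}E)\ne0\,.
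\]
Lemma \ref{flat} now gives $r+c\le s+c\le h$.  By the Auslander-Buchsbaum
Equality,
\[
\depth Q'_\fP=h-r\ge c\,.
\]
This holds for all primes of $Q'$ containing $\bsf$, so the proper ideal
$(\bsf)Q'$ has grade at least $c$.  Hence $\bsf$ is regular on $Q'$, and so
also on $Q_\fp$.
\end{proof}

\section{Andr\'e-Quillen homology}
\label{sec:aq}

We first combine the preceding results into a statement about complete
rings, and then deduce the theorems in the Introduction.

\begin{chunk}
\label{standard}
We use the following properties of cotangent complexes; see \cite{hca},
\cite{Qu}.  They commute with localization and flat base change.  A
composition of homomorphisms yields an exact triangle, and hence a
Jacobi-Zariski exact sequence.  The cotangent complex of a map essentially
of finite type is represented by a non-negative complex of finite free
modules.  If $I\subset Q$ is generated by a regular sequence and $R=Q/I$,
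then $\LL RQ\simeq\Sigma(I/I^2)$, so $\aq iRQ-=0$ for $i\ge2$.
\end{chunk}

\begin{theorem}
\label{local}
Let $Q\to R\to S$ be as in {\rm\ref{setup}}.  Assume that we are in the
split case, or that $S$ is Gorenstein at its primes of height at most $1$.
The conditions below are then equivalent.
\begin{enumerate}[{\quad\rm(i)}]
\item $\aq nSRk=0$ for some $n\ge3$.
\item $\tau_{\le n}\LL RQ$ is perfect for some $n\ge2$.
\item The ideal $I$ is generated by a regular sequence.
\item $\aq nSRk=0$ for all $n\ge3$.
\end{enumerate}
\end{theorem}

\begin{proof}
As $\bsg$ is $Q$-regular, the Jacobi-Zariski sequence gives
\[
\aq nSRk\cong\aq{n-1}RQk\qquad\text{for}\qquad n\ge3\,.
\]
Thus, (iii) implies (iv), and it is clear that (iv) implies (i).

If (i) holds, then a minimal free complex representing $\LL RQ$ is zero in
degree $n-1\ge2$, cf.\ \ref{perfect}.  Its truncation $\tau_{\le n-1}$ is a
bounded complex of finite free modules, so (ii) holds.

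Condition (ii) is \eqref{star}, so it implies (iii) by Theorems
\ref{small height} and \ref{purity}.
\end{proof}

\begin{chunk}
\label{cohen}
A \emph{Cohen factorization} of a local homomorphism $Q\to(R,\fm,k)$ is a
factorization $Q\to Q'\to\wh R$ of the map to the completion, where $Q'$ is
a complete local ring, $Q\to Q'$ is flat and local with regular closed
fiber, and $Q'\to\wh R$ is surjective.  One always exists, by
\cite[(1.1)]{AFH}.  The homomorphism is \emph{complete intersection at}
$\fm$ if $\Ker(Q'\to\wh R)$ is generated by a regular sequence.  This does
not depend on the factorization; see \cite[(2.7), (2.8)]{AI}.  For
arbitrary rings the definition is applied after localization.  By
\cite[(1.7)]{lci} there are isomorphisms
\[
\aq nRQk\cong\aq n{\wh R}{Q'}k\qquad\text{for}\qquad n\ge2\,.
\]
\end{chunk}

\begin{proof}[Proof of Theorem {\rm I}]
Fix $\fn\in\Spec S$, with residue field $k$, and set $\fm=\vf^{-1}(\fn)$.
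Let $\wh S$ and $\wh R$ be the completions of $S_\fn$ and $R_\fm$.  The
maps $\psi$ and $\vf$ induce a retract $\wh S\to\wh R\to\wh S$.  Sending
indeterminates $\bsx$ to generators of $\Ker(\wh R\to\wh S)$, we obtain a
surjection $Q=\wh S[[\bsx]]\to\wh R$ with kernel contained in $(\bsx)$.
This is the split case of \ref{setup}.  Furthermore, $S_\fn\to Q\to\wh R$
and $R_\fm\to\wh R\to\wh S$ are Cohen factorizations.  By \ref{cohen} and
Theorem \ref{local}, the following are equivalent:
\begin{enumerate}[{\quad\rm(a)}]
\item $\aq nSRk=0$ for some $n\ge3$.
\item $\aq nSRk=0$ for all $n\ge3$.
\item $\psi$ is complete intersection at $\fm$.
\end{enumerate}
This yields (ii) $\implies$ (v) $\implies$ (iv).  The implications
(ii) $\implies$ (i) $\implies$ (iii) $\implies$ (iv) are evident.

If (iv) holds, then so does (b) for each maximal ideal $\fn$.  As $\vf$ is
surjective, \ref{standard} and \ref{perfect} show that $(\LL SR)_\fn$ is
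represented by a complex of free modules concentrated in degrees at most
$2$.  Hence $\aq nSRN_\fn=0$ for all $n\ge3$, all $S$-modules $N$, and all
maximal ideals $\fn$.  This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem {\rm II}]
We may assume that $(R,\fm)$ and $(S,\fn)$ are local.  The ring $R$ is a
localization of an $S$-subalgebra generated by finitely many elements
$a_1,\dots,a_e$.  Replacing $a_i$ by $a_i-\psi\vf(a_i)$, we obtain a
surjection $Q=S[x_1,\dots,x_e]_{(\fn,\bsx)}\to R$ whose kernel $I$ lies in
$(\bsx)$.

By \ref{standard}, the complex $\LL RQ$ is the mapping cone of a chain map
$R^e\to\LL RS$, with $R^e$ in degree $0$.  For $n\ge2$ the cone and
$\LL RS$ have the same module $\Coker(\dd_{n+1})$.  Thus, (i) holds if and
only if $\tau_{\le n}\LL RQ$ is perfect for some $n\ge2$.  By faithfully
flat base change along $Q\to\wh Q=\wh S[[\bsx]]$, this is equivalent to the
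same condition for $\LL{\wh R}{\wh Q}$.  By the split case of Theorem
\ref{local}, that condition holds if and only if $I\wh Q$ is generated by a
regular sequence.  This is (ii), since $S\to\wh Q\to\wh R$ is a Cohen
factorization.
\end{proof}

\begin{proof}[Proof of Theorem {\rm III}]
Choose a Cohen factorization $Q\to Q'\to\wh R$ of $\psi$, and then a Cohen
factorization $Q'\to Q''\to\wh S$ of the composition $Q'\to\wh R\to\wh S$.
Setting $R''=Q''\otimes_{Q'}\wh R$, we get surjections of complete local
rings
\[
Q''\longrightarrow R''\longrightarrow\wh S\,.
\]
The maps $Q\to Q''$ and $R\to R''$ are flat with regular closed fibers.
Hence $Q\to Q''\to\wh S$ and $R\to R''\to\wh S$ are Cohen factorizations of
$\vf\circ\psi$ and of $\vf$, respectively.  By \ref{cohen}, the kernel of
$Q''\to\wh S$ is generated by a regular sequence, and
$\aq iSRl\cong\aq i{\wh S}{R''}l$ for $i\ge2$.

Theorem \ref{local} now shows that these modules vanish for all $i\ge3$,
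and that $\Ker(Q''\to R'')=\Ker(Q'\to\wh R)Q''$ is generated by a regular
sequence.  As $Q'\to Q''$ is flat and local, $\Ker(Q'\to\wh R)$ is
generated by a regular sequence as well.
\end{proof}

\begin{remark}
The section in Theorem I and the Gorenstein hypothesis in Theorem III are
needed only for Lemma \ref{cycle}.  Everything else in Sections
\ref{sec:models}--\ref{sec:height} holds for every ideal $I$ contained in
an ideal generated by a regular sequence.
\end{remark}

\end{document}
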